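# Cloaking by anomalous localized resonance in three dimensions with fixed homogeneous isotropic materials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth core–shell body in $\mathbb R^3$, made of homogeneous isotropic materials, that cloaks point sources by anomalous localized resonance. Only the loss $\delta$ varies. As $\delta\to0$, the dissipated power is at least $c\,\delta^{-1+\varepsilon}$, while the field stays bounded outside a fixed ball. The result holds for the Lamé system and for the scalar equation, at any prescribed frequency. The main step is the construction of a smooth closed surface whose Neumann–Poincaré operator has an infinite-dimensional kernel.

## 1. Introduction

Consider a source near a shell of negative material with loss $\delta$. *Cloaking by anomalous localized resonance* (CALR) occurs if, as $\delta\to0$, the dissipated power $E_\delta$ tends to infinity while the field $u_\delta$ stays bounded outside a fixed ball. The field at unit power, $u_\delta/\sqrt{E_\delta}$, then tends to zero outside that ball.

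### Previous results

In two dimensions, CALR occurs with fixed homogeneous isotropic materials, both in electrostatics [MN, A1] and in elastostatics [AJKKY, AKKY]. In three dimensions, the following is known.

* For the scalar equation with such materials, CALR fails for concentric balls [A2] and for smooth strictly convex bodies [KLO, AKMN]. A flat piece of interface can make the field unbounded [KLO], which is weaker than CALR.
* CALR occurs for the scalar equation with specially designed *inhomogeneous* shells, obtained by folding or reflection [A3, Ng].
* For homogeneous spherical shells, large power is obtained by *retuning the material* to spherical harmonics of increasing degree [LLL1, DLL1, LLL2, DLL2]. In the elastic cloak of Li, Li and Liu [LLL2], the shear contrast is $-(n_0+2)/(n_0-1)$ with $n_0=n_0(\delta)\to\infty$, and the source is purely toroidal.

To my knowledge, no bounded three-dimensional structure of fixed homogeneous isotropic materials was known to produce CALR, in elasticity or in electrostatics. We construct one.

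### Setting

We treat two models together.

**(S)** The field is scalar, $\mathfrak e(u,v)=\mathfrak e'(u,v)=\nabla u\cdot\nabla v$, and $\mathbf e=1$.

**(L)** The field is $\mathbb C^3$-valued, $\mathbf e=(0,0,1)$, and
$$\mathfrak e(u,v)=\lambda\operatorname{div}u\operatorname{div}v+2\nabla^su:\nabla^sv,\qquad \lambda>-2/3,$$
where $\nabla^s$ is the symmetric gradient. The density $\mathfrak e'$ is the same expression with any $\lambda'>-2$ in place of $\lambda$.

Let $D$ be a smooth bounded domain containing the closure of the ball $B_\rho=B(0,\rho)$. The shell is $\Sigma=D\setminus\overline{B_\rho}$. For a frequency $\omega\ge0$ and a core stiffness $t>0$, put
$$\mathfrak a_\delta(u,v)=\int_{\mathbb R^3\setminus D}\big(\mathfrak e(u,v)-\omega^2u\cdot v\big)-\int_\Sigma\big(\mathfrak e'(u,v)-\omega^2u\cdot v+i\delta\,\mathfrak e(u,v)\big)+\int_{B_\rho}\big(t\,\mathfrak e(u,v)-\omega^2u\cdot v\big).$$
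In (L), the host is an arbitrary ordinary isotropic solid with normalized shear modulus. The lossless shell has Lamé parameters $(-\lambda',-1)$ and density $-1$.

A *source* is a compactly supported distribution $F$ in $\mathbb R^3\setminus\overline D$. Let $u_\delta$ be the outgoing solution (decaying, if $\omega=0$) of $\mathfrak a_\delta(u_\delta,\cdot)=F$, and set
$$E_\delta=\delta\,\mathcal E(u_\delta),\qquad \mathcal E(u)=\int_\Sigma\mathfrak e(u,\bar u).$$
We use cylindrical coordinates $(r,\theta,z)$. A point source $F=(a_0+\sum_{l=1}^3a_l\partial_l)\boldsymbol\delta_y$, with real scalars or vectors $a_l$, is *admissible* if either

* $(\mathbf e\cdot a_1,\mathbf e\cdot a_2)\ne0$, or
* $a_1=a_2=a_3=0$ and $\mathbf e\cdot a_0\neq0$.

This includes all electric dipoles not parallel to the axis, all point forces with an axial component, and generic elastic moment tensors.

### Results

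**Theorem 1.** *Fix either model and any $\omega\ge0$. There are a smooth body of revolution $D$, diffeomorphic to a ball, with $0\in D\subset\{r\le1\}$, and a number $\ell>0$ with the following property.*

*Let $R>1$ and $0<\varepsilon<1$. For every sufficiently small $\rho$ there is $t_0$ such that, for almost every $t>t_0$, there is $R_1>R+1$ for which the following hold.*

1. *For every admissible point source at any point $y$ with $1<r(y)<R$ and $-\ell<y_3<0$, we have $E_\delta\ge c\,\delta^{-1+\varepsilon}$ for all small $\delta$, with $c>0$.*
2. *For every source supported in $B_{R_1}$, we have $\sup_{0<\delta\le1}\sup_{|x|\ge R_1}|u_\delta(x)|<\infty$.*
3. *For every source supported in $\{|x|>R_1\}$, we have $E_\delta=O(\delta)$.*

*In model (S) with $\omega=0$, the same conclusions hold with $t=1$ for almost every sufficiently small $\rho$.*

Thus CALR occurs for all the sources in part 1. The last sentence of the theorem covers the classical two-phase problem of [A1]. The rate is nearly optimal, since $E_\delta=O(\delta^{-1})$ always.

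**Theorem 2.** *There is a smooth surface in $\mathbb R^3$, diffeomorphic to a sphere, whose Neumann–Poincaré operator has an infinite-dimensional kernel. The same is true for the elastic Neumann–Poincaré operator of any ordinary isotropic solid.*

In the plane, discs and lemniscates have this property [KPS]. I know of no earlier example in three dimensions.

The surface comes from a fixed point theorem and is finely tuned. We do not claim stability under perturbation of the shape, or a sharp cloaking radius.

### Method

In the angular mode $m$, the lossless problem reduces to an operator $-\partial_z^2-m^2f''/f+\dots$, where $r=f(z)$ is the meridian. We put infinitely many shallow grooves in a convex surface and tune them simultaneously, so that the $j$-th groove creates a null vector in the mode $q^j$. A small core then shifts these zero eigenvalues by exponentially small amounts, as in the planar annulus. Averaging over the core parameter prevents any eigenvalue from being too small.

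To leading order, the same differential equation governs infinitesimal bendings of surfaces of revolution, where tuning the meridian goes back to Cohn-Vossen [CV]. Testing against lossless modes follows [KLSW], and comparison with lossless solutions follows [Ng].

We use standard elliptic theory, analytic perturbation theory [K], and the classical and semiclassical pseudodifferential calculi [H, Z].

## 2. The boundary operator

Let $\Gamma=\partial D$ be a smooth surface of revolution diffeomorphic to a sphere, with outer normal $\nu$. Let $\mathsf R_\theta$ denote rotation about the axis.

A scalar field is in *mode $m$* if $u(\mathsf R_\theta x)=e^{im\theta}u(x)$. A vector field is in mode $m$ if $u(\mathsf R_\theta x)=e^{im\theta}\mathsf R_\theta u(x)$. Its circular components $u_1\pm iu_2$ and $u_3$ are then in modes $m\pm1$ and $m$.

All boundary operators below preserve modes, and a smoothing operator is $O(|m|^{-\infty})$ on mode $m$. By reflection symmetry it suffices to treat $m\ge0$. Shifting the contour in the Fourier integral gives the following principle.

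> **(R)** If $\theta\mapsto u(\mathsf R_\theta x)$ extends holomorphically to $|\operatorname{Im}\theta|\le\sigma$ with bound $M$, then the mode-$m$ component of $u$ at $x$ is at most $CMe^{-\sigma(|m|-1)}$.

For $\phi$ on $\Gamma$, let $\Lambda_+\phi$ be minus the traction (conormal derivative) of the outgoing host solution with trace $\phi$. Let $\Lambda_-\phi$ be the $\mathfrak e'$-traction of the solution in $D$, with trace $\phi$, associated with $\mathfrak e'-\omega^2$. There is no core at this stage. The transmission operator is
$$T=\Lambda_+-\Lambda_- .$$

The interior Dirichlet problem is coercive on modes $|m|\ge m_0$, because $\|u\|\le C|m|^{-1}\|\nabla u\|$ there. To define $\Lambda_-$ on the remaining modes when $\omega>0$, add the term $i1_B\Pi u$ to the interior equation. Here $B\Subset D$ is a ball centred on the axis and $\Pi$ projects onto those modes. By unique continuation the problem becomes uniquely solvable. Neither the symbol of $\Lambda_-$ nor its action on high modes changes.

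The maps $\Lambda_\pm$ are classical pseudodifferential operators of order one. They depend continuously on $\Gamma$ in the $C^\infty$ topology, and each homogeneous term of their symbols is a smooth function of a finite jet of $\Gamma$. The operators built from them below inherit these properties.

Put $T^{\rm re}=(T+T^*)/2$. The form $-\operatorname{Im}\langle\Lambda_+\phi,\phi\rangle$ is a weighted squared norm of the far-field pattern, and it vanishes if $\omega=0$. The pattern is entire in the direction, so (R) gives
$$\|\operatorname{Im}\Lambda_+\|_{L^2\to H^1}=O(e^{-\sigma|m|})\quad\text{on mode }m,\text{ for every }\sigma. \tag{2.1}$$

In model (S), set $P=T^{\rm re}$ and $U=Z=I$. In model (L), the Hodge decomposition gives a unitary map
$$U(\psi,\psi_1,\psi_2)=\nu\times\nabla_\Gamma(-\Delta_\Gamma)^{-1/2}\psi+\nabla_\Gamma(-\Delta_\Gamma)^{-1/2}\psi_1+\psi_2\nu$$
onto $L^2(\Gamma;\mathbb C^3)$, where $\psi$ and $\psi_1$ have mean zero.

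The half-space Dirichlet-to-Neumann symbol has eigenvalue $|\xi|$ on $\nu\times\xi$. On the two vectors $i\xi/|\xi|\pm\nu$ it has eigenvalues $2|\xi|$ and $2|\xi|\frac{\lambda+1}{\lambda+3}$, and these two are exchanged when the half-space is reflected. So the principal symbol of $T$ has eigenvalues
$$0,\qquad \frac{4|\xi|}{\lambda'+3},\qquad-\frac{4|\xi|}{\lambda+3}.$$
Separating $\psi$ from $(\psi_1,\psi_2)$, we get
$$U^*T^{\rm re}U=\begin{pmatrix}P_0&M\\M^*&N\end{pmatrix},$$
where $P_0$ and $M$ have order zero and $N$ is elliptic of order one. Let $N^{-1}$ be a self-adjoint parametrix that is the exact inverse on modes $|m|\ge m_0$, increasing $m_0$ if necessary. Define
$$P=P_0-MN^{-1}M^*,\qquad Z\psi=U(\psi,-N^{-1}M^*\psi).$$
In both models, on high modes,
$$T^{\rm re}Z\psi=U(P\psi,0),\qquad\|Z\psi\|\ge\|\psi\|. \tag{2.2}$$

Write $(\zeta,m)$ for the variables dual to $(z,\theta)$. Let $\mathrm{II}$ be the second fundamental form, positive on spheres.

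**Lemma 3.**

(a) *$P$ is self-adjoint of order zero, with principal symbol*
$$p=\varkappa\,\mathrm{II}(\xi^\perp,\xi^\perp)/|\xi|^2,\qquad \xi^\perp=\nu\times\xi,$$
*where $\varkappa=1$ in (S) and $\varkappa=3$ in (L).*

(b) *On a piece of the cylinder $r=1$, the full symbol of $P$ at $\zeta=0$ is $O(m^{-2})$.*

(c) *In (L), let $u$ be the interior or exterior solution with trace $Z\psi$. The map $\psi\mapsto\operatorname{div}u|_\Gamma$ has order zero. On a piece of the cylinder, its principal symbol vanishes at $\zeta=0$.*

The scalar case of (a) is known; see [MR].

*Proof.* By locality, symbols on a cylindrical piece can be computed on the infinite cylinder, where all the operators are Fourier multipliers. The solutions with trace $\mathbf e\,e^{im\theta}$ are $\mathbf e$ times planar scalar solutions, and in (L) they are divergence free. Hence $T$ multiplies $\mathbf e\,e^{im\theta}$ by $0$ if $\omega=0$, and otherwise by
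$$-\frac{\omega H_m^{(1)\prime}(\omega)}{H^{(1)}_m(\omega)}-\frac{\omega J_m'(\omega)}{J_m(\omega)}=\Big(m-\frac{\omega^2}{2m}\Big)-\Big(m-\frac{\omega^2}{2m}\Big)+O(m^{-2}).$$
Since $U(e^{im\theta},0)$ is a unimodular multiple of $\mathbf e\,e^{im\theta}$, this proves (b).

The half-space solution polarized along $\xi^\perp$ is divergence free, so the order-one symbol in (c) vanishes. The cylinder solutions give the rest of (c).

For (a), note that $MN^{-1}M^*$ has order $-1$. Write $\Gamma$ as a graph over a tangent plane. By dilation, the order-zero symbol at the point of tangency is linear in $\mathrm{II}$ and independent of $\omega$. Invariance under rotations and reflections of the tangent plane forces
$$|\xi|^2p=\varkappa'\,\mathrm{II}(\xi,\xi)+\varkappa\,\mathrm{II}(\xi^\perp,\xi^\perp).$$
Part (b) gives $\varkappa'=0$. On the unit sphere with $\omega=0$, $T$ acts on scalar harmonics of degree $n$ by $(n+1)-n=1$. It acts on the toroidal fields $\nu\times\nabla_\Gamma Y_n$ by $(n+2)-(n-1)=3$. This determines $\varkappa$. ∎

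Where $\Gamma$ is given by $r=f(z)$, the principal curvatures are $-f''(1+f'^2)^{-3/2}$ and $f^{-1}(1+f'^2)^{-1/2}$. From now on $\xi$ denotes $\zeta/m$. Then (a) reads
$$p=A(z,\xi)\,\big(\xi^2-V(z)\big),\qquad V=f''/f, \tag{2.3}$$
where $A>0$ is smooth and even in $\xi$.

## 3. Reduction to a Sturm–Liouville operator

Let $\mathcal G$ be a $C^\infty$-compact family of surfaces as above, each of the form $r=f(z)$ for $|z|\le2z_1$. Assume that for some $c_0>0$, on each of them,
$$\{p\le3c_0\}\subset\{|z|<z_1/2,\ |\zeta|<|m|\}. \tag{3.1}$$
All constants in this section are uniform on $\mathcal G$. Let $P_m$ be the restriction of $P$ to mode $m$.

For large $C$, the principal symbol of $P-C\partial_\theta^2(1-\Delta_\Gamma)^{-1}$ is at least $3c_0$. Gårding's inequality and elliptic regularity give, on mode $m$,
$$\langle P\psi,\psi\rangle\ge2c_0\|\psi\|^2-C(1+m^2)\|\psi\|_{H^{-1}}^2, \tag{3.2}$$
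$$\|\psi\|_{H^k}\le C_k\big(\|(P-\mu)\psi\|_{H^k}+(1+|m|)^k\|\psi\|\big)\qquad(-\|P\|\le\mu\le c_0). \tag{3.3}$$
By (3.2) and Weyl's law for $\Delta_\Gamma$, the spectrum of $P_m$ below $2c_0$ is discrete, and at most $C(1+m^2)$ eigenvalues are $\le c_0$.

Put $h=1/m$ and $\Omega=\{|z|\le z_1/2,\ |\xi|\le1\}$. On the band $|z|<2z_1$, identify mode $m$ unitarily with $L^2(dz)$.

**Lemma 4.** *There are $k_0,C_0$ such that, for $\Gamma\in\mathcal G$ and large $m$, there is a Dirichlet operator*
$$H_m=-\partial_z^2-m^2V+\beta\quad\text{on }[-z_1,z_1],\qquad\beta=m\beta_1(z)+\beta_2(z;m),$$
*with the following properties. The functions $\beta_1,\beta_2$ are real and uniformly bounded with all derivatives, and*
$$|\beta_2|\le C_0,\qquad|\beta_1(z)|\le C_0J(z),\qquad J(z):=\sum_{k\le k_0}|\partial_z^k(f-1)(z)|.$$

(a) *If the $k$-th eigenvalue of $H_m$ is $\le-1$, then the $k$-th min–max value of $P_m$ is negative. If it is $\ge1$, that value is positive.*

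(b) *Every unit vector $\psi\in\ker P_m$ equals $Qv+O(m^{-\infty})$, where*
$$v\in C_c^\infty(-z_1,z_1),\qquad\|v\|\asymp1,\qquad H_mv=O(m^{-\infty}).$$
*Here $Q$ is a semiclassical operator whose principal symbol equals $A^{-1/2}$ near $\Omega$. The remainders hold in every Sobolev norm.*

*Proof.* On the band, $P_m$ is a semiclassical operator with Weyl symbol $p+hp_{-1}+\cdots$. The operator $P$ commutes with complex conjugation and with $\theta\mapsto-\theta$. Hence $P_m$ is real and self-adjoint, and its symbol is real and even in $\xi$.

The value $p_{-1}(z,0)$ is a smooth function of a finite jet of $f$ at $z$. By Lemma 3(b) it vanishes at the jet of $f\equiv1$. So $p_{-1}(z,0)=O(J(z))$ for a suitable $k_0\ge2$.

By Whitney's theorem, a smooth function $b(z,\xi)$ that is even in $\xi$ can be written as $\tilde b(z,\xi^2)$. Here $\tilde b$ is smooth, also for negative second argument, with bounds controlled by those of $b$. Thus
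$$b=\tilde b(z,V(z))+(\xi^2-V)\,b^\sharp,\qquad\tilde b(z,V(z))=b(z,0)+O(|V(z)|), \tag{3.4}$$
with $b^\sharp$ smooth and even.

Start with $Q=\mathrm{Op}^w(A^{-1/2})$, cut off evenly outside a neighbourhood of $[-z_1,z_1]\times[-1,1]$. There the symbol of $Q^*P_mQ$ is
$$\xi^2-V+hp_{-1}/A+O(h^2).$$
Suppose that the term of order $h^k$ is $h^kb$. Replace $Q$ by $Q(1-\frac12h^k\mathrm{Op}^w(b^\sharp))$. By (3.4), that term becomes a function of $z$ alone. Earlier terms are unchanged, and all symbols remain real and even.

Induction on $k\ge1$ and Borel summation give
$$Q^*P_mQ=h^2H_m+O(h^\infty)\quad\text{microlocally near }\Omega. \tag{3.5}$$
The step $k=1$ gives the bound on $\beta_1$.

By (3.1) and ellipticity, the eigenfunctions of $P_m$ and of $h^2H_m$ with nonpositive eigenvalues are microlocalized in $\Omega$, up to $O(h^\infty)$. There are only polynomially many of them, so the same holds uniformly on their spans.

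If $H_m$ has $k$ eigenvalues $\le-1$, then on the span of their eigenfunctions
$$\langle P_mQv,Qv\rangle\le(-h^2+O(h^\infty))\|v\|^2.$$
So the $k$-th min–max value of $P_m$ is negative.

If that min–max value is $\le0$, apply a compactly supported microlocal inverse of $Q$ to the first $k$ eigenfunctions of $P_m$. This gives a $k$-dimensional space on which $\langle H_mv,v\rangle\le O(h^\infty)\|v\|^2$. So the $k$-th eigenvalue of $H_m$ is less than $1$. This proves (a). The same inverse and (3.5) give (b). ∎

## 4. Construction of the surface

### One groove

For potentials $W_s$ on $[0,1]$, consider $-\partial_x^2-\tau^2W_s$. Let $\mu_k^N(\tau,s)$ be its Neumann eigenvalues on $[0,1]$, and let $\mu_k^D(\tau,s)$ be its Dirichlet eigenvalues on $[0,\frac9{10}]$, with $k\ge1$.

**Lemma 5.** *There are $W\in C^\infty[0,1]$, $0\le\chi\in C_c^\infty(0,1)$, $K\geq1$, $0<\varepsilon_0\le1$ and an even integer $q\ge4$ with the following properties. We have $W=-K$ on $[0,\frac1{20}]\cup[\frac{19}{20},1]$, and $K\ge40\int W_+$. For $W_s=W-s\chi$ with $0\le s\le1$:*

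(a) *$\int_0^1(\frac12|v'|^2-\tau^2W_s|v|^2)\ge\varepsilon_0\tau^2\int_0^1|v|^2$ for $0<\tau\le1/q$ and all $v\in H^1(0,1)$;*

(b) *$\mu_1^D(1,0)\le-\varepsilon_0$ and $\mu_1^N(1,1)\ge\varepsilon_0$;*

(c) *$\mu^D_{\tau/2}(\tau,s)\le-\varepsilon_0\tau$ and $\mu^N_{\tau/2+1}(\tau,s)\ge\varepsilon_0\tau$ for all even integers $\tau\ge q$.*

Thus $s$ changes the number of negative eigenvalues at $\tau=1$, and at no other integer power of $q$.

*Proof.* For large $c$, let $I=\{|x-\frac12|\le c^{-1/2}\}$. Choose $W$ equal to $c-c^2(x-\frac12)^2$ near $I$, negative off $I$, at least $-1$ on $[\frac1{10},\frac9{10}]$, and with the required end values. On $\mathbb R$, the harmonic oscillator corresponding to this parabola has eigenvalues
$$c\tau(2k-1-\tau),\qquad k\ge1. \tag{4.1}$$

We have $\int W_+=\frac43\sqrt c$. A fixed test function, supported in $[\frac1{10},\frac9{10}]$ and equal to one near $\frac12$, therefore gives $\mu^D_1(1,0)<0$ when $c$ is large.

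Let $\chi\in C_c^\infty((0,1)\setminus I)$ increase to $+\infty$ on $(0,1)\setminus I$. Then $\mu_1^N(1,1)$ tends to the lowest Dirichlet eigenvalue on $I$. That eigenvalue is positive, because the lowest eigenvalue (4.1) is zero at $\tau=1$. Fix $\chi$ so that $\mu_1^N(1,1)>0$. This gives (b).

As $\tau\to0$, the lowest Neumann eigenvalue of $-\frac12\partial_x^2-\tau^2W$ is $-\tau^2\int W+O(\tau^4)$. Since $\int W<0$ and $W_s\le W$, (a) holds for large $q$.

For (c), take smooth cutoffs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ near $I$ and $\chi_1$ is supported where $W_s$ is the parabola. The quadratic form of each of the Dirichlet, Neumann and oscillator problems equals the sum of its values on $\chi_1v$ and $\chi_2v$, up to $O(1)\|v\|^2$. The three forms agree on $\chi_1v$, and each is at least $c'\tau^2\|\chi_2v\|^2$ on $\chi_2v$.

By min–max, the eigenvalues of any two of these problems satisfy $\mu_k\ge\min(\tilde\mu_k,c'\tau^2)-C$. Now use (4.1) with $k=\tau/2$ and $k=\tau/2+1$, taking $q$ large and $\varepsilon_0$ small. ∎

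### Infinitely many grooves

For $i\ge1$, let $I_i=[\frac1{i+1},\frac1i]$, $d_i=|I_i|$ and $\alpha_i=(q^id_i)^{-2}$. The sequence $\alpha_i$ is decreasing. Let $x\in[0,1]$ be the increasing affine coordinate on $I_i$. Fix a smooth $\chi_0\ge0$ that vanishes on $[0,\frac9{10}]$ and equals one near $1$.

The parameters are a small $\ell\ge0$, a large integer $i_0$, and a sequence $s=(s_i)_{i\ge i_0}$ in $[0,1]$. Define
$$V(z)=\begin{cases}\alpha_iW_{s_i}(x)-K(\alpha_{i-1}-\alpha_i)\chi_0(x),&z\in I_i,\ i\ge i_0,\\-K\alpha_i-K(\alpha_{i-1}-\alpha_i)\chi_0(x),&z\in I_i,\ 2\le i<i_0,\\0,&-\ell\le z\le0,\\-e^{1/(z+\ell)},&z<-\ell.\end{cases}$$
The pieces match smoothly, and $|\partial^kV|\le C_ki^{2k}\alpha_i$ on $I_i$. So $V$ is smooth, with bounds uniform in the parameters.

Solve $f''=Vf$ with $f(0)=1$ and $f'(0)=0$. Fix a small $z_1$, independent of the parameters, such that $\frac34\le f\le\frac54$ on $|z|\le2z_1$.

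We have $f=1$ on $[-\ell,0]$, and $f$ is concave for $z<0$. Since $K/20\ge2\int W_+$, the integral of $Vf$ over any initial segment of any $I_i$ is nonpositive. Hence $f'\le0$ for $z>0$, and $f\le1$ throughout.

Let $f_*$ correspond to $\ell=0$, $i_0=\infty$. Then $f_*''<0$ for $z\ne0$. Complete this profile to a smooth convex surface of revolution $\Gamma_*$ with positive Gaussian curvature off the circle $z=0$.

Define $\Gamma$ by using $f$ on $|z|\le z_1$, interpolating between $f$ and $f_*$ with a fixed cutoff on $z_1\le|z|\le2z_1$, and using $\Gamma_*$ elsewhere. Then $D\subset\{r\le1\}$.

As $\ell\to0$ and $i_0\to\infty$, we have $\Gamma\to\Gamma_*$ in $C^\infty$, uniformly in $s$. On $\Gamma_*$, the symbol $p$ is nonnegative and vanishes only at $z=\zeta=0$. So the surfaces with $\ell$ small and $i_0\le\infty$ large form a compact family $\mathcal G$ satisfying (3.1). In particular, $C_0$ and $k_0$ do not depend on $\ell$, $i_0$ or $s$.

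**Proposition 6.** *For $\ell>0$ small and then $i_0$ large, there is $s$ such that $\ker P_{q^j}\neq0$ for every $j\ge i_0$.*

*Proof.* Put $\alpha(z)=\alpha_i$ on $I_i$, and $\alpha=|V|$ for $z\le0$. Integrating and differentiating $f''=Vf$ gives
$$J\le Ci^{2k_0}\alpha_i\ \text{ on }I_i,\qquad J\le C|z+\ell|^{-2k_0}\alpha\ \text{ for }z<-\ell.$$
Thus $J^2\le C\alpha$ on $[-z_1,z_1]$, and
$$|\beta|\le\tfrac12\varepsilon_0m^2\alpha+C_1, \tag{4.2}$$
with $C_1$ independent of $m$ and of the parameters.

Let $m=q^j$ with $j\ge i_0$. For an interval $X$, write
$$\mathfrak h_X(v)=\int_X|v'|^2+(\beta-m^2V)|v|^2.$$
Rescaling $I_i$ to $[0,1]$ produces the operator of Lemma 5 with $\tau=q^{j-i}$, plus $d_i^2\beta$, plus a nonnegative potential supported in $[\frac9{10},1]$. We treat three regions.

*Left of $I_j$.* Let $X=[-z_1,a]$, where $a=\frac1{j+1}$ or $a\in[-\ell,0]$. Lemma 5(a) and (4.2) give
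$$\mathfrak h_X(v)\ge\int_X\tfrac12|v'|^2+(\tfrac12\varepsilon_0m^2\alpha-C_1)|v|^2.$$
If $1/i_0\le\ell$ and $3\ell<z_1$, then
$$\int_{-2\ell}^a|v|^2\le6\int_{-3\ell}^{-2\ell}|v|^2+24\ell^2\int_X|v'|^2.$$
Fix $\ell$ so that also $24\ell^2(C_1+1)\le\frac14$. Since $\alpha\ge e^{-1/\ell}$ for $z\le-2\ell$, taking $i_0$ large gives
$$\mathfrak h_X(v)\ge\int_X\tfrac14|v'|^2+|v|^2\qquad(v\in H^1(X)). \tag{4.3}$$

*The intervals $I_i$ with $i_0\le i\le j$.* Here $\tau\ge1$, and for large $i_0$,
$$d_i^2|\beta|\le C(\tau i^{2k_0}q^{-i}+d_i^2)\le\tfrac12\varepsilon_0\tau.$$
So the bounds in Lemma 5(b),(c) survive with $\varepsilon_0/2$ in place of $\varepsilon_0$. In the original scale they have size $\varepsilon_0\tau/(2d_i^2)\ge1$.

*The interval $[1/i_0,z_1]$.* Here $V\le-\alpha$ and $m^2\alpha\ge d_{i_0}^{-2}$. By (4.2), $\beta-m^2V\ge1$ for large $i_0$.

Set $n_j=\frac12\sum_{i_0\le i<j}q^{j-i}$. Dirichlet–Neumann bracketing now shows that the $(n_j+1)$-th eigenvalue of $H_m$ is $\le-1$ if $s_j=0$, and is $\ge1$ if $s_j=1$. This holds *whatever the other $s_i$ are*. The same bracketing shows that
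$$\text{the Dirichlet realization of }H_m\text{ on }[1/j,z_1]\text{ has no spectrum in }(-1,1). \tag{4.4}$$

Let $\mu_j(s)$ be the $(n_j+1)$-th min–max value of $P_{q^j}$. By Lemma 4, it is negative on the face $s_j=0$ and positive on the face $s_j=1$. It is continuous in the product topology, because $s\mapsto\Gamma$ is continuous into $C^\infty$.

By Schauder's theorem, the map
$$s\mapsto\big(\min\{1,\max\{0,s_j-\mu_j(s)\}\}\big)_{j\ge i_0}$$
of the Hilbert cube has a fixed point. The signs on the faces exclude $s_j\in\{0,1\}$ at that point, so $\mu_j(s)=0$ for all $j$. By (3.2), these values are eigenvalues. ∎

**Proof of Theorem 2.** Take $\omega=0$, and $\lambda'=\lambda$ in (L). By (2.2), $\ker T$ is infinite-dimensional. Let $\mathcal S$ be the single layer operator, which is invertible, and let $\mathcal K^*$ be the Neumann–Poincaré operator. The jump relations give
$$T\mathcal S=-(\tfrac12+\mathcal K^*)-(-\tfrac12+\mathcal K^*)=-2\mathcal K^*.$$
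So $\ker\mathcal K^*$ is infinite-dimensional. ∎

From now on, $D$ and $\ell$ are fixed as in Proposition 6.

## 5. The null modes away from the surface

For $m=q^j$, choose a unit vector $\psi_j\in\ker P_m$. Let $w_j$ be the field on $\mathbb R^3$ formed by the interior and exterior solutions with trace $Z\psi_j$. By (3.3), every Sobolev norm of its Cauchy data is polynomially bounded in $m$.

By Green's representation formula, the interior field extends holomorphically to a fixed complex ball about $0$. So (R) gives, for small $\rho$,
$$\|w_j\|_{H^1(B_\rho)}\le C_\rho\,m^C(C_2\rho)^m, \tag{5.1}$$
with $C_2$ independent of $\rho$.

For the exterior field, take a point with $r\ge1+1/m$ and rotate it by a complex angle $\theta$ with $e^{|\operatorname{Im}\theta|}\le r-1/m$. Its complexified squared distance to a point of $\Gamma$ at radius $r'\le1$ has real part at least
$$r^2+r'^2-2rr'\cosh\operatorname{Im}\theta\ge(r-r'e^{|\operatorname{Im}\theta|})^2\ge m^{-2}.$$
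Green's formula and (R) therefore give
$$|w_j|+|\nabla w_j|\le m^Cr^{-m}\quad\text{on bounded subsets of }\{r>1\}. \tag{5.2}$$
For $r\le1+1/m$, this bound follows directly from elliptic regularity.

We need a matching lower bound. Let $g=(x_1-ix_2)^{-m}=r^{-m}e^{im\theta}$.

**Proposition 7.** *Fix $y$ with $r(y)>1$ and $-\ell<y_3<0$. For large $j$ there are numbers $\gamma_j$ with $|\gamma_j|\ge m^{-C}$ such that, at $y$,*
$$w_j=\gamma_j\big(g\,\mathbf e+O(m^{-1}r^{-m})\big),\qquad\partial_lw_j=\gamma_j\big(\partial_lg\,\mathbf e+O(r^{-m})\big).$$
*Consequently, every admissible source at $y$ satisfies*
$$|\langle F,w_j\rangle|\ge m^{-C}r(y)^{-m}\quad\text{for large }j. \tag{5.3}$$

*Proof.* **Step 1: the profile is not small at $y_3$.** Write $\psi_j=Qv+O(m^{-\infty})$ as in Lemma 4(b). In this step, inequalities hold up to $O(m^{-\infty})$.

On $[-\ell,0]$ we have $V=J=0$, so the potential of $H_m$ is bounded there with all derivatives. Hence $|v'(y_3)|\le C\|v\|_{H^1(-\ell,y_3)}$. Integration by parts and (4.3) give $\|v\|^2_{H^1(-z_1,y_3)}\le4|v'(y_3)v(y_3)|$. Together these yield
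$$\|v\|_{H^1(-z_1,y_3)}+|v'(y_3)|\le C|v(y_3)|.$$

On $[0,1/j]$ the potential is $O(j^4)$. Gronwall's inequality for $j^2|v|+|v'|$ on this interval gives
$$\sup_{[y_3,1/j]}|v|\le e^{Cj}|v(y_3)|\le m^C|v(y_3)|.$$
Finally, subtract from $v$ a fixed cutoff times $v(1/j)$ and use (4.4). This gives $\|v\|_{L^2(1/j,z_1)}\le Cm^2|v(1/j)|$.

Since $\|v\|\asymp1$, we conclude that $|v(y_3)|\ge m^{-C}$. By the differential equation, $\tilde v=v/v(y_3)$ is then bounded on $[-\ell,0]$ with all derivatives, uniformly in $j$.

**Step 2: boundary values.** A semiclassical operator of order zero acts on such a function as multiplication by its principal symbol at $\xi=0$, up to $O(1/m)$. The part of $\tilde v$ away from $y_3$ is polynomially bounded, so it contributes $O(m^{-\infty})$ near $y_3$.

Apply this to $ZQ$ and to the operator of Lemma 3(c) composed with $Q$. On $\Gamma$, near $z=y_3$, the exterior field satisfies
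$$w_j=\gamma_j\big(\tilde v\,e^{im\theta}\mathbf e+O(1/m)\big),\qquad\operatorname{div}w_j=O(\gamma_j/m)\ \text{ in (L)}. \tag{5.4}$$
The remainders hold with all $z$-derivatives, and $\gamma_j$ is a fixed nonzero multiple of $v(y_3)$.

**Step 3: a barrier.** Fix $k\geq 0$. Let $G$ be a scalar function in mode $n$, with $|n-m|\le1$, on the ring $\{1\le r\le L,\ |z-y_3|\le\eta\}$. Suppose that
$$|G|\le m^Cr^{-m},\qquad|G|\le1\text{ on }r=1,\qquad|(\Delta+k^2)G|\le mr^{-m}.$$
We claim that $|G|\le C'r^{-m}$ on any ring of the same form with smaller $L$ and $\eta$.

The function $Y=r^ne^{-in\theta}G$ satisfies $|\mathcal LY|\le Lm$, where
$$\mathcal L=\partial_r^2+\frac{1-2n}r\partial_r+\partial_z^2+k^2.$$
Set
$$b=2L^2r+Lm^C\Big[\Big(\frac rL\Big)^n+r\,\frac{\cosh(n^{1/4}(z-y_3))}{\cosh(n^{1/4}\eta)}\Big].$$
For large $m$, we have $\mathcal Lr\le-n/L$, and $\mathcal L$ is negative on both terms in brackets. Thus $b>0$, $\mathcal Lb<-|\mathcal LY|$, and $b\ge|Y|$ on the boundary. The maximum principle, applied to $\operatorname{Re}(cY)/b$ with $|c|=1$, gives $|Y|\le b$. On the smaller ring the bracket is $O(m^{-\infty})$, which proves the claim.

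If the $z$-derivatives of the boundary values are bounded, elliptic estimates on balls and half-balls of radius $1/m$ also give $|\nabla G|\le C'mr^{-m}$.

**Step 4: conclusion.** In (L), apply Step 3 to a constant multiple of $m\operatorname{div}w_j/\gamma_j$, with $k^2=\omega^2/(\lambda+2)$. The hypotheses follow from (5.2) and (5.4). We obtain $\nabla\operatorname{div}w_j=O(\gamma_jr^{-m})$. Therefore
$$(\Delta+\omega^2)\big(w_j/\gamma_j-\tilde vg\,\mathbf e\big)=-(\lambda+1)\nabla\operatorname{div}w_j/\gamma_j-(\tilde v''+\omega^2\tilde v)g\,\mathbf e=O(r^{-m}).$$
In (S), the divergence term is absent.

Apply Step 3 to the circular components of $m(w_j/\gamma_j-\tilde vg\,\mathbf e)$. Since $\tilde v(y_3)=1$, this gives the asymptotics. Estimate (5.3) follows because
$$\Big|\sum_{l=1}^3(\mathbf e\cdot a_l)\partial_lg\Big|=mr^{-m-1}\,|\mathbf e\cdot a_1-i\,\mathbf e\cdot a_2|.\qquad∎$$

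## 6. An exponential bound for the lossless problem with a core

We first show that the core is felt by every mode that is close to resonance.

**Lemma 8.** *Fix $\rho>0$. Let $\psi$ be a unit vector in mode $m$ with $\|\psi\|_{H^1}\le Cm$. Let $u$ be the coreless interior solution with trace $Z\psi$. Then $\|u\|_{L^2(B_\rho)}\ge e^{-C'm}$ for large $m$.*

*Proof.* Let $\sigma$ be the distance to $\Gamma$ in a collar inside $D$, and put $\vartheta=e^{\kappa\sigma}-1$. We use the following Carleman estimate. For $\kappa$ fixed and large, all large $\tau$, and all $v$ vanishing near the inner edge of the collar,
$$\tau^3\|e^{\tau\vartheta}v\|^2+\tau\|e^{\tau\vartheta}\nabla v\|^2+\tau^3\|v\|_\Gamma^2\le C\|e^{\tau\vartheta}\Delta v\|^2+C\tau\|\nabla_\Gamma v\|_\Gamma^2. \tag{6.1}$$
We recall the proof because the boundary terms matter.

Up to first-order terms, $\Delta=\partial_\sigma^2-\mathsf L(\sigma)$. Here $\mathsf L$ is self-adjoint on $L^2(\Gamma)$, $\langle\mathsf LY,Y\rangle\asymp\|\nabla_\Gamma Y\|^2$, and $|\langle\mathsf L'Y,Y\rangle|\le C\langle\mathsf LY,Y\rangle$. Put $Y=e^{\tau\vartheta}v$ and $b=\tau\vartheta'$. Then $e^{\tau\vartheta}(\partial_\sigma^2-\mathsf L)v=\mathsf SY+\mathsf AY$, where
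$$\mathsf SY=Y''-\mathsf LY+b^2Y,\qquad \mathsf AY=-2bY'-b'Y.$$
Integration by parts in $\sigma$ gives
$$\begin{aligned}2\operatorname{Re}\int\langle\mathsf SY,\mathsf AY\rangle={}&\int\Big(4b'\|Y'\|^2+4b^2b'\|Y\|^2-2b\langle\mathsf L'Y,Y\rangle+2b''\operatorname{Re}\langle Y',Y\rangle\Big)\\&+\Big[2b\|Y'\|^2+2b^3\|Y\|^2-2b\langle\mathsf LY,Y\rangle+2b'\operatorname{Re}\langle Y',Y\rangle\Big]_{\sigma=0},\end{aligned}$$
$$\int b\langle\mathsf LY,Y\rangle=\int\Big(b^3\|Y\|^2-b\|Y'\|^2-\operatorname{Re}\langle b'Y'+b\,\mathsf SY,Y\rangle\Big)-\big[b\operatorname{Re}\langle Y',Y\rangle\big]_{\sigma=0}.$$
Since $b'=\kappa b$, the second identity shows that for large $\kappa$ the term $4b^2b'\|Y\|^2$ absorbs the $\mathsf L'$ term and also controls $\int b\langle\mathsf LY,Y\rangle$. The mixed terms and the first-order terms of $\Delta$ are absorbed for large $\tau$. This proves (6.1).

In (L), the interior equations are
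$$(\Delta+\omega^2)u=-(\lambda'+1)\nabla\operatorname{div}u,\qquad\Big(\Delta+\frac{\omega^2}{\lambda'+2}\Big)\operatorname{div}u=0.$$
By (2.2) and Lemma 3(c),
$$\|u\|_\Gamma\ge1,\qquad\|u\|_{H^1(\Gamma)}+\|\operatorname{div}u\|_{H^1(\Gamma)}\le Cm.$$
Let $\chi$ be a collar cutoff equal to one near $\Gamma$. Put $\mathsf M=\|u\|_{H^2(D')}$, where $\operatorname{supp}\nabla\chi\subset D'\Subset D$. Applying (6.1) to $\chi\operatorname{div}u$ gives
$$\|e^{\tau\vartheta}\nabla(\chi\operatorname{div}u)\|^2\le Cm^2+e^{C\tau}\mathsf M^2.$$
Applying it next to $\chi u$ gives
$$\tau^3\le C\tau m^2+e^{C\tau}\mathsf M^2.$$
In (S), only the second application is needed. Taking $\tau$ to be a large multiple of $m$ yields $\mathsf M\ge e^{-Cm}$.

Solutions of constant-coefficient elliptic systems satisfy the interior three-ball inequality. Hence, for some $a\in(0,1)$,
$$\mathsf M\le C\|u\|_{L^2(B_\rho)}^{a}\|u\|_{L^2(D)}^{1-a}.$$
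Since $\|u\|_{L^2(D)}\le Cm$, the lemma follows. ∎

Now insert the core. Let $u^t$ solve the lossless Dirichlet problem in $D$, with the core present and with trace $\phi$. Let $\Lambda_-(t)\phi$ be its $\mathfrak e'$-traction on $\Gamma$, and put $T(t)=\Lambda_+-\Lambda_-(t)$. We will use the following uniqueness fact.

> **(U)** A solution of the homogeneous problem, outgoing in $\mathbb R^3$ or with zero trace on $\Gamma$, vanishes if $\mathfrak e(u,\bar u)=0$ throughout the core or throughout the shell.

Indeed, in that region $u$ is a rigid motion (a constant in (S)), and the equation forces it to be zero if $\omega>0$. Its traction vanishes. By uniqueness for the Cauchy problem, $u$ equals the same rigid motion everywhere. The condition at infinity or on $\Gamma$ makes it zero.

**Proposition 9.** *For each small $\rho$ there is $t_0$ such that, for almost every $t>t_0$, the operator $T(t)$ is invertible on every mode and*
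$$\|T(t)^{-1}\|_{H^1\to H^1}\le Ce^{C|m|}\quad\text{on mode }m. \tag{6.2}$$
*In (S) with $\omega=0$, the same holds for $t=1$ and almost every small $\rho$.*

*Proof.* **The interior problem.** Split $H_0^1(D)$ into $H_0^1(\Sigma)$ and the range of an extension operator from $H^1(B_\rho)$. The form $\int_\Sigma\mathfrak e'$ is coercive on $H_0^1(\Sigma)$, since $\lambda'>-2$. Modulo compact terms, the Schur complement on the other summand is $t$ times a coercive form plus a fixed bounded form.

So the Dirichlet problem is Fredholm of index zero for complex $t$ with $|t|>t_0$. It is injective when $\operatorname{Im}t<0$, by taking imaginary parts and using (U). By the analytic Fredholm theorem, it is invertible outside a discrete set of $t$.

Off that set, $T(t)-T$ is smoothing and analytic in $t$. For real $t$, define $P(t)$ and $Z(t)$ as in Section 2. Their symbols are those of $P$ and $Z$. Hence (2.2), (3.2), (3.3) and Lemma 8 hold for them, locally uniformly in $t$.

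**A fixed mode.** On one mode, $P_0$ is positive modulo compact operators by (3.2), and $N$ is Fredholm of index zero. The block $M:H^2\to H^1$ is compact. So $T(t):U(H^1\oplus H^2)\to H^1$ is Fredholm of index zero on that mode. In (S), the second summand is absent.

For $\operatorname{Im}t<0$, this operator is injective by (U), since absorption and radiation have the same sign. Thus it is invertible outside a discrete set of $t$.

**High modes.** Let $t$ range over a compact real interval on which the interior problem is invertible. Let $\psi$ be a unit vector in a high mode, and put $\phi=Z(t)\psi$. Stationarity of $u^t$ and (2.2) give
$$\langle\partial_tP(t)\psi,\psi\rangle=\langle\partial_tT(t)\phi,\phi\rangle=\int_{B_\rho}\mathfrak e(u^t,\overline{u^t})\ge0.$$
Let $u$ be the coreless solution with trace $\phi$. Coercivity on high modes gives
$$\|u-u^t\|_{H^1(D)}\le C\|u^t\|_{H^1(B_\rho)}.$$
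Modes $m\ge2$ are orthogonal to rigid motions. Korn's inequality therefore yields
$$\langle\partial_tP(t)\psi,\psi\rangle\ge c\|u\|^2_{L^2(B_\rho)}. \tag{6.3}$$

By (3.3), Lemma 8 and (6.3), the ordered eigenvalues of $P_m(t)$ are nondecreasing in $t$, and they have derivative at least $e^{-Cm}$ while they lie in $(-c_0,c_0)$. At most $Cm^2$ of them enter that interval. So the set of $t$ for which $P_m(t)$ has spectrum in $[-e^{-(C+1)m},e^{-(C+1)m}]$ has measure $O(m^2e^{-m})$.

By the Borel–Cantelli lemma, for almost every $t$ we have $\|P_m(t)^{-1}\|\le e^{(C+1)m}$ for all large $m$. Block elimination and (3.3) give (6.2) for $T^{\rm re}(t)$ on these modes. By (2.1), the bound passes to $T(t)$. The finitely many remaining modes were treated above.

**The two-phase case.** Take (S) with $\omega=0$ and $t=1$, and use $\rho$ as the parameter. Let $H$ be harmonic in $D$, with expansion $\sum H_n$ into homogeneous harmonic polynomials at $0$. Put
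$$S_\rho H=\sum_{n\ge1}2n\rho^{2n+1}|x|^{-2n-1}H_n.$$
The function equal to $H+S_\rho H$ in $\Sigma$ and to $\sum(2n+1)H_n$ in $B_\rho$ satisfies the transmission conditions on $\partial B_\rho$.

For small $\rho$, the map $H|_\Gamma\mapsto S_\rho H|_\Gamma$ is smoothing, analytic in $\rho$, and $O(\rho^3)$. So each trace $\phi$ determines $H$. The resulting transmission operator $T_\rho$ is self-adjoint and differs from $T$ by an analytic smoothing family.

Apply Green's identity to the solution and its $\rho$-derivative, between $\Gamma$ and a small fixed sphere surrounding the core. The $\rho$-derivative vanishes on $\Gamma$, and the terms containing $\partial_\rho H_n$ cancel. We obtain
$$\langle\partial_\rho T_\rho\phi,\phi\rangle=\sum_{n\ge1}2n(2n+1)^2\rho^{2n}\|H_n\|^2_{L^2(S^2)}. \tag{6.4}$$
On modes $m\ne0$, this sum controls $\|H\|^2_{L^2(B_\rho)}+\|S_\rho H\|^2_{L^2(\Gamma)}$. Hence it controls $\|u\|_{L^2(B_\rho)}^2$, where $u$ is the harmonic extension of $\phi$. This replaces (6.3), and the argument for high modes is unchanged.

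On a fixed mode, the values of $\rho>0$ at which $T_\rho$ is not invertible are isolated. Otherwise an analytic eigenvalue branch would vanish identically, and (6.4) would make its eigenfunction constant. But $T_\rho1=\Lambda_+1\ne0$. ∎

## 7. Proof of Theorem 1

Choose $\rho$ small, with $C_2\rho\le R^{-2q/\varepsilon}$, and choose the core so that (6.2) holds.

We may assume that $F$ is smooth. To arrange this, subtract from $u_\delta$ the free-space potential of $F$, cut off to a small neighbourhood of $\operatorname{supp}F$. This changes neither $E_\delta$, nor the field outside that neighbourhood, nor $\langle F,w_j\rangle$.

Restrict $\mathfrak a_\delta$ to a large ball, adding the exact exterior Dirichlet-to-Neumann term on its boundary. Let $\|\cdot\|_1$ be the $H^1$ norm on that ball. The form is symmetric, and for $0\le\delta\le1$,
$$-\operatorname{Im}\mathfrak a_\delta(u,\bar u)\ge\delta\mathcal E(u),\qquad\operatorname{Re}\mathfrak a_\delta(u,\bar u)+C\mathcal E(u)\ge c\|u\|_1^2-C\|u\|_{L^2}^2. \tag{7.1}$$
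With (U), these inequalities give unique solvability for $\delta>0$. They also give
$$\|u_\delta\|_1\le C\big(\mathcal E(u_\delta)^{1/2}+1\big). \tag{7.2}$$
Indeed, if (7.2) failed, a normalized sequence would converge weakly to a homogeneous solution with $\mathcal E=0$. That limit would be nonzero by (7.1) and compactness, contradicting (U).

Combining (7.2) with $\delta\mathcal E(u_\delta)\le C\|u_\delta\|_1$ gives
$$\delta\|u_\delta\|_1\le C. \tag{7.3}$$
In particular, $E_\delta=O(\delta^{-1})$.

**Part 1.** Let $m=q^j$. Green's formula gives
$$\langle F,w_j\rangle=\mathfrak a_\delta(w_j,u_\delta)=\int_\Gamma TZ\psi_j\cdot u_\delta+\int_{B_\rho}\big((t\mathfrak e+\mathfrak e')(w_j,u_\delta)-2\omega^2w_j\cdot u_\delta\big)-i\delta\int_\Sigma\mathfrak e(w_j,u_\delta).$$
We have $T^{\rm re}Z\psi_j=0$. By (2.1) and (5.1), the right side is at most $m^C((C_2\rho)^m+\delta)\|u_\delta\|_1$ in modulus. Since $r(y)<R$, (5.3) gives, for large $j$,
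$$R^{-m}\le\big(R^{-2qm/\varepsilon}+\delta\big)\|u_\delta\|_1.$$

Given a small $\delta$, take the least $j$ with $R^{-2qm/\varepsilon}\le\delta$. Minimality gives $R^{-m}>\delta^{\varepsilon/2}$. Thus $\|u_\delta\|_1\ge\frac12\delta^{-1+\varepsilon/2}$, and (7.2) yields $E_\delta\ge c\,\delta^{-1+\varepsilon}$.

**Lossless solutions for distant sources.** Let $G\in L^2$ be supported in a fixed bounded subset of $\{|x|>R_1-1\}$, and let $u^{\rm in}$ be its free-space potential. The lossless problem with source $G$ reduces to
$$T(t)\phi=\Lambda_+u^{\rm in}+(\text{traction of }u^{\rm in})\quad\text{on }\Gamma.$$
By (R), the mode-$m$ part of the right side has $H^1$ norm at most $C(C_3/R_1)^{|m|}\|G\|_{L^2}$, where $C_3$ depends only on $D$.

Choose $R_1>R+1$ so large that this decay beats the growth in (6.2). Summing over modes gives an outgoing solution $v_G$ with
$$\mathfrak a_0(v_G,\cdot)=G,\qquad\|v_G\|_1\le C\|G\|_{L^2}.$$

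**Part 2.** For $G$ supported in $\{R_1-1<|x|<R_1+1\}$, symmetry gives
$$\langle G,u_\delta\rangle=\mathfrak a_0(v_G,u_\delta)=\langle F,v_G\rangle+i\delta\int_\Sigma\mathfrak e(u_\delta,v_G).$$
By (7.3), this is $O(\|G\|_{L^2})$ uniformly in $\delta$. So $u_\delta$ is bounded in $L^2$ on that annulus. Interior estimates bound it, with its derivatives, near $|x|=R_1$. The exterior representation formula then bounds it on $|x|\ge R_1$.

**Part 3.** Here the lossless solution $v_F$ exists, and
$$\mathfrak a_\delta(u_\delta-v_F,\cdot)=i\delta\int_\Sigma\mathfrak e(v_F,\cdot).$$
The first inequality in (7.1) gives $\mathcal E(u_\delta-v_F)\le\mathcal E(v_F)$. Hence $E_\delta\le4\delta\,\mathcal E(v_F)$. ∎

## References

[A1] H. Ammari, G. Ciraolo, H. Kang, H. Lee, G. W. Milton, *Spectral theory of a Neumann–Poincaré-type operator and analysis of cloaking due to anomalous localized resonance*, Arch. Ration. Mech. Anal. 208 (2013), 667–692.

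[A2] The same authors, Part II, Contemp. Math. 615 (2014), 1–14.

[A3] The same authors, *Anomalous localized resonance using a folded geometry in three dimensions*, Proc. R. Soc. A 469 (2013), 20130048.

[AJKKY] K. Ando, Y.-G. Ji, H. Kang, K. Kim, S. Yu, *Spectral properties of the Neumann–Poincaré operator and cloaking by anomalous localized resonance for the elasto-static system*, arXiv:1510.00989.

[AKKY] K. Ando, H. Kang, K. Kim, S. Yu, *Cloaking by anomalous localized resonance for linear elasticity on a coated structure*, arXiv:1612.08384.

[AKMN] K. Ando, H. Kang, Y. Miyanishi, T. Nakazawa, *Surface localization of plasmons in three dimensions and convexity*, arXiv:2007.16157.

[CV] S. Cohn-Vossen, *Unstarre geschlossene Flächen*, Math. Ann. 102 (1930), 10–29.

[DLL1] Y. Deng, H. Li, H. Liu, *On spectral properties of Neumann–Poincaré operator and plasmonic resonances in 3D elastostatics*, arXiv:1702.06460.

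[DLL2] Y. Deng, H. Li, H. Liu, *Spectral properties of Neumann–Poincaré operator and anomalous localized resonance in elasticity beyond quasi-static limit*, arXiv:1908.05064.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[K] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[KLO] H. Kettunen, M. Lassas, P. Ola, *On absence and existence of the anomalous localized resonance without the quasi-static approximation*, arXiv:1406.6224.

[KLSW] R. V. Kohn, J. Lu, B. Schweizer, M. I. Weinstein, *A variational perspective on cloaking by anomalous localized resonance*, Comm. Math. Phys. 328 (2014), 1–27.

[KPS] D. Khavinson, M. Putinar, H. S. Shapiro, *Poincaré's variational problem in potential theory*, Arch. Ration. Mech. Anal. 185 (2007), 143–184.

[LLL1] Hongjie Li, Jingzhi Li, Hongyu Liu, *On quasi-static cloaking due to anomalous localized resonance in $\mathbb R^3$*, arXiv:1502.06679.

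[LLL2] Hongjie Li, Jinhong Li, Hongyu Liu, *On novel elastic structures inducing plasmonic resonances with finite frequencies and cloaking due to anomalous localized resonances*, arXiv:1704.07981.

[MN] G. W. Milton, N.-A. P. Nicorovici, *On the cloaking effects associated with anomalous localized resonance*, Proc. R. Soc. A 462 (2006), 3027–3059.

[MR] Y. Miyanishi, G. Rozenblum, *Eigenvalues of the Neumann–Poincaré operator in dimension 3: Weyl's law and geometry*, arXiv:1812.00582.

[Ng] H.-M. Nguyen, *Cloaking via anomalous localized resonance for doubly complementary media in the quasistatic regime*, J. Eur. Math. Soc. 17 (2015), 1327–1365; for finite frequency, arXiv:1511.08053.

[Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
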